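# Approximating Sparsest Cut in Graphs Excluding a Minor

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a quasi-polynomial time $(2+\varepsilon)$-approximation for Sparsest-Cut with general demands on every proper minor-closed family. Under the Unique Games Conjecture, no smaller constant is possible for all these families unless NP has randomized quasi-polynomial algorithms. For every $\delta>0$ we also obtain a constant factor that does not depend on the excluded minor, in time $n^{O((\log n)^\delta)}$. In polynomial time we obtain the factor $O(\sqrt{\log\log\log n})$. All three algorithms round part of the Sherali–Adams hierarchy.

## 1 Introduction

Sparsest-Cut is a basic graph partitioning problem, closely tied to multicommodity flows and to embeddings into $L_1$. Chlamtac, Krauthgamer and Raghavendra [CKR10] showed that the Sherali–Adams hierarchy approximates it on graphs of treewidth $r$ within a factor that depends only on $r$. They asked whether the method extends to graphs excluding a minor, and whether the factor can be made an absolute constant. This paper treats the two questions together.

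**Problem definition.** The input is a graph $G=(V,E)$ on $n$ vertices with rational capacities $\mathrm{cap}\ge0$, and a set $D$ of vertex pairs with rational demands $\mathrm{dem}>0$. For a function $c$ on pairs, $c(S)$ is its sum over the pairs with exactly one end in $S\subseteq V$, and $c\cdot d=\sum_{uv}c(uv)d(u,v)$. The goal is to minimize $\mathrm{cap}(S)/\mathrm{dem}(S)$. The ends of the demand pairs are the *terminals*, and $k\le n$ is their number. We write $\mathrm{poly}$ for a fixed polynomial in the input length.

**Minors and tree decompositions.** Throughout, $G$ has no $K_h$ minor, where $h\ge3$. We may assume that $G$ is connected, by adding bridges of capacity zero. A graph of treewidth $r$ has no $K_{r+2}$ minor. Our tree decompositions are rooted. The *boundary* $B_a$ of a node $a$ is the intersection of its bag with its parent's bag, and is empty at the root.

### 1.1 Results

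Our algorithms are randomized. Their guarantees always hold, and the running times are expectations.

**Theorem 1.1.** *For every $\varepsilon\in(0,1)$, Sparsest-Cut on $K_h$-minor-free graphs can be approximated within $2+\varepsilon$ in time $\exp(h^{O(1)}\varepsilon^{-1}\log^2k)\cdot\mathrm{poly}$.*

The time is quasi-polynomial even for $h=(\log n)^{O(1)}$. Gupta, Talwar and Witmer [GTW13] proved that, under the Unique Games Conjecture, every factor below 2 is NP-hard on graphs of some constant treewidth. So, assuming this conjecture and that NP has no randomized quasi-polynomial algorithms, 2 is exactly the quasi-polynomial threshold for a factor valid on all proper minor-closed families.

Theorem 1.1 is the case $q=1$ of a tradeoff. Put
$$\rho(q)=\min\{2q,\ 3+3\sqrt{2q}\}.$$

**Theorem 1.2.** *For every integer $q\ge1$, the factor $(1+\varepsilon)\rho(q)$ can be achieved on $K_h$-minor-free graphs in time*
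$$\exp\!\big(h^{O(1)}q^2\varepsilon^{-1}(\log k)^{1+1/(2^q-1)}\big)\cdot\mathrm{poly}.$$

**Theorem 1.3.** *The factor $O(\sqrt{\log\log\log k})$ can be achieved on $K_h$-minor-free graphs in time $k^{h^{O(1)}}\cdot\mathrm{poly}$. The constant in the factor does not depend on $h$.*

| Graphs | Factor | Time | Reference |
|---|---|---|---|
| treewidth $r$ | $C(r)$ | $(2^rn)^{O(1)}$ | [CKR10] |
| treewidth $r$ | $2$ | $n^{O(r)}$ | [GTW13] |
| planar | $2+\varepsilon$ | $n^{O(\log^2n)}$ | [CGKL21] |
| planar | $O(1)$ | polynomial | [Ope26a] |
| no $K_h$ minor | $O_h(\sqrt{\log n})$ | polynomial | [Rao99] |
| no $K_h$ minor | $2+\varepsilon$ | $n^{O(\log n)}$ | Theorem 1.1 |
| no $K_h$ minor | $O(\sqrt{\log(2/\delta)})$ | $n^{O((\log n)^\delta)}$ | Theorem 1.2 |
| no $K_h$ minor | $O(\sqrt{\log\log\log n})$ | polynomial | Theorem 1.3 |

*Table 1: General demands. In the running times, $h,\varepsilon,\delta$ are fixed.*

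The proofs also bound the integrality gap. A *level-$t$ Sherali–Adams solution* gives each set of at most $t$ vertices a distribution on its $\{0,1\}$-labelings, and these distributions agree on intersections. It defines the distance $d(u,v)=\Pr[u,v\text{ get different labels}]$.

**Corollary 1.4.** *On $K_h$-minor-free graphs, the Sherali–Adams relaxation of level $h^{O(1)}q^2\varepsilon^{-1}(\log n)^{1+1/(2^q-1)}$ has integrality gap at most $(1+\varepsilon)\rho(q)$.*

**Techniques.** We reroute the capacities of $G$ so that they fit a tree decomposition of logarithmic depth, while barely increasing their cost in a given fractional solution. The boundary sizes can be prescribed separately at every depth. We make a few depths very narrow, and let the linear program remember their labels for a long time. Any two terminals are then joined by a Markov chain of at most $2q$ steps. We show that rounding along $s$ steps loses a factor of only $O(\sqrt s)$.

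### 1.2 The GNRS excluded-minor conjecture

Gupta, Newman, Rabinovich and Sinclair [GNRS04] conjectured that the flow-cut gap of $K_h$-minor-free graphs is bounded in terms of $h$. Recent preprints of OpenAI prove this for planar graphs [Ope26a] and for bounded treewidth [Ope26b]. The conjecture does not give Theorems 1.1 and 1.2, since expanders show that the flow-cut gap grows with $h$. Conversely, our results do not bound that gap.

They do imply an embedding theorem. Suppose a shortest-path metric $d$ of $G$ comes from a Sherali–Adams solution of level $h^{O(1)}\varepsilon^{-1}\log^2n$. By Corollary 1.4, for all capacities and demands there is a cut of sparsity at most $(2+\varepsilon)(\mathrm{cap}\cdot d)/(\mathrm{dem}\cdot d)$. By linear programming duality, $d$ embeds into $L_1$ with distortion $2+\varepsilon$.

### 1.3 Related work

**Rounding on tree decompositions.** Our rounding procedure is that of [CKR10], and so is the use of a variance potential to analyze it. Remembering ancestors in a shallow decomposition is the idea of [GTW13]. Chalermsook et al. [CKM+21] and Cohen-Addad, Mömke and Verdugo [CMV21] remember only selected ancestors. The nested scheme of Section 3.2 follows [CKM+21], who bound the loss along $s$ steps by $O(s^2)$. Cohen-Addad, Gupta, Klein and Li [CGKL21] obtained $2+\varepsilon$ for planar graphs by working in the planar dual.

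**Embeddings into low treewidth.** Cohen-Addad, Le, Pilipczuk and Pilipczuk [CLPP23] embedded minor-free metrics into polylogarithmic treewidth with expected distortion $1+\varepsilon$. Le [Le26] recently reached treewidth $O_h(\varepsilon^{-1}\log n)$. Räcke [Räc08] and Andersen and Feige [AF09] showed how to convert guarantees for distances into guarantees for capacities.

For fixed $h$, and with $n$ in place of $k$, Theorem 1.1 can also be obtained by combining [Le26], [AF09] and [GTW13]. We have not seen this consequence stated. Using [CKM+21] instead of [GTW13] gives a weaker form of Theorem 1.2, with factor $O(1/\delta^2)$, and does not improve on [Rao99] in polynomial time.

Our separator theorem (Theorem 5.1) is a counterpart of Le's balanced cuts. Both start from balls of equal measure, and both are applied in a recursion like that of [CLPP23]. Le's proof uses the Robertson–Seymour structure theorem and a hitting-set bound exponential in $h$. Ours uses neither, and its constants are polynomial in $h$. It relies on the connected zero-extension procedure of Englert et al. [EGK+14].

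### 1.4 Discussion and further questions

We fall short of an absolute constant in polynomial time on all instances. For fixed $h$ and $\delta>0$, Theorem 1.2 gives one when $k\le2^{(\log n)^{1-\delta}}$. Two questions remain.

1. Is there an absolute constant factor in polynomial time for every fixed $h$? By Section 3.4, an absolute constant factor in time $2^{O(r)}\mathrm{poly}$ for treewidth $r$ would suffice.
2. Can the factor 2 be beaten for each fixed $h$? The hardness result of [GTW13] approaches 2 only as $h$ grows.

## 2 Technical Overview

A fractional solution gives a metric $d$ on $V$. Call $\mathrm{cap}\cdot d$ its *volume*. Moving the capacity of an edge $uv$ onto a walk from $u$ to $v$ decreases no cut. We may therefore reroute edges freely, as long as the volume grows little.

**Example: the grid.** Take the $N\times N$ grid with unit lengths and capacities, and place $w$ evenly spaced *portals* on its middle column. Rerouting the edges that cross the column through the portals adds $O(N^2/w)$ to the volume. This is an $O(1/w)$ fraction, and the two halves now share only $w$ vertices. Section 5 proves the same tradeoff for all minor-free graphs, with arbitrary lengths and capacities.

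Applying it recursively gives a decomposition of depth $L=O(\log k)$. We can choose any boundary sizes $w_1,\dots,w_L$ with $\sum_t1/w_t$ small. If all sizes are about $L/\varepsilon$ and every node remembers all its ancestors, the linear program has size $\exp(O(L^2/\varepsilon))$. This gives Theorem 1.1.

**Forgetting ancestors.** To save time, nodes must forget most ancestors. Suppose every $\tau$-th depth is special. There are only $L/\tau$ special depths, so their boundaries can have size about $L/\tau$. With $L$ bits we can remember $\tau$ of these boundaries, and they span $\tau^2$ depths. Each step of the Markov chain thus squares the range covered, and $O(\log\log L)$ steps reach the leaves. The square-root bound on the loss then gives Theorem 1.3.

## 3 The Algorithm

### 3.1 A decomposition with prescribed boundaries

The following theorem is proved in Section 6.

**Theorem 3.1.** *There is $C_0=h^{O(1)}$, $C_0\ge1$, with the following property. Let $d$ be a metric on $V$, let $\emptyset\ne X\subseteq V$, let $4^L>|X|$, and let $w_1,\dots,w_L$ be positive integers. In expected polynomial time one can compute capacities $\mathrm{cap}'\ge0$ on the pairs of $V$, and a tree decomposition $(U_a)$ of depth at most $L$ of the graph they define. Each node is marked* inner *or* final, *and the following hold.*

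1. *$\mathrm{cap}'(S)\ge\mathrm{cap}(S)$ for every $S\subseteq V$.*
2. *$\mathrm{cap}'\cdot d\le\exp(C_0\sum_t1/w_t)\;\mathrm{cap}\cdot d$.*
3. *A node $a$ of depth $t\ge1$ has $|B_a|\le C_0w_t$.*
4. *An inner node $a$ has depth $t<L$ and $|U_a\setminus B_a|\le C_0w_{t+1}$. Moreover, $U_a\setminus B_a\subseteq B_b$ for every child $b$.*
5. *A final node $a$ is a leaf, and $X\cap U_a\subseteq B_a$.*

*Each value of $\mathrm{cap}'$ is a sum of input capacities with multiplicities at most $(2n)^L$.*

In the algorithm, $X$ is the set of terminals and $L$ is the least integer with $4^L>k$.

Put $W_a=U_a$ for inner nodes and $W_a=B_a$ for final nodes. Every terminal lies in some $W_a$. Assign each pair with $\mathrm{cap}'>0$ to one node whose bag contains it. For a labeling $f$ of $W_a$, let $\psi_a(f)$ be the least capacity of pairs assigned to $a$ that an extension of $f$ to $U_a$ cuts. This is a minimum cut computation.

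The vertices of $U_a\setminus W_a$ occur in no other bag. Hence every labeling $f$ of $\bigcup_aW_a$ extends to a cut $S_f$ with $\mathrm{cap}'(S_f)=\sum_a\psi_a(f)$.

### 3.2 An LP relaxation

Fix integers $1=\tau_1<\tau_2<\dots<\tau_{q+1}$, each dividing the next, with $\tau_{q+1}>L$. The *rank* of a depth $t\in\{1,\dots,L\}$, and of the nodes at that depth, is the largest $j$ with $\tau_j\mid t$. We will choose $w_t=w^{(j)}$ depending only on the rank.

A node $a$ *remembers* a non-root ancestor $a'$, possibly $a$ itself, if no node on the path from $a'$ to $a$ has larger rank than $a'$. Define
$$M_a=\bigcup_{a\text{ remembers }a'}B_{a'},\qquad W_a^+=W_a\cup M_a.$$
If $b$ is a child of $a$, then $B_b\subseteq M_b\subseteq M_a\cup B_b\subseteq W_a^+$. Also, every vertex of $W_b$ that occurs in the bag of a proper ancestor lies in $B_b$. So the sets $W_a^+$ form a tree decomposition in which $b$ has boundary $M_b$.

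The remembered ancestors of rank $j$ have depths between two consecutive multiples of $\tau_{j+1}$. Therefore
$$|W_a^+|\le K:=2C_0\sum_{j:\,\tau_j\le L}\frac{\tau_{j+1}}{\tau_j}\,w^{(j)}.\tag{1}$$

For every node $a$ and demand pair $e$, the LP has a probability distribution $\mu_{a,e}$ on the labelings of $W_a^+\cup e$. There are two kinds of constraints.

- The marginal $\mu_a$ of $\mu_{a,e}$ on $W_a^+$ does not depend on $e$.
- If $b$ is a child of $a$, then $\mu_{a,e}$ and $\mu_{b,e}$ agree on $M_b\cup e$.

Let $z_e$ be the probability under $\mu_{a,e}$ that the ends of $e$ get different labels. It does not depend on $a$. For a parameter $\lambda>0$, the objective is
$$\text{minimize}\quad\sum_a\mathbb E_{\mu_a}\psi_a-\lambda\sum_{e\in D}\mathrm{dem}(e)\,z_e.\tag{2}$$
The LP has size $2^{O(K)}\mathrm{poly}$.

### 3.3 Rounding the LP

Sample the labels of the root bag from its distribution. Then visit the nodes from the top down. At node $b$, sample the labels of $W_b^+\setminus M_b$ from $\mu_b$, conditioned on the labels already chosen on $M_b$. Call the resulting distribution $\mu$. By induction on the depth, its marginal on every $W_a^+$ is $\mu_a$.

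The next lemma is proved in Section 4.

**Lemma 3.2.** *Every demand pair $e=\{x,y\}$ satisfies $\Pr_{f\sim\mu}[f(x)\ne f(y)]\ge z_e/\rho(q)$.*

**Lemma 3.3.** *In time $2^{O(K)}\mathrm{poly}$ one can either find $S$ with $\mathrm{cap}'(S)<\rho(q)\lambda\,\mathrm{dem}(S)$, or conclude that $\mathrm{cap}'(S)\ge\lambda\,\mathrm{dem}(S)$ for all $S$.*

*Proof.* Every cut $S$ gives an LP solution of value at most $\mathrm{cap}'(S)-\lambda\,\mathrm{dem}(S)$. So the second conclusion holds if the optimum of (2) is nonnegative. Otherwise, Lemma 3.2 gives
$$\mathbb E_\mu\big[\mathrm{cap}'(S_f)-\rho(q)\lambda\,\mathrm{dem}(S_f)\big]<0.$$
Fix the labels one at a time, keeping the conditional expectation negative. The distribution $\mu$ is a product of one factor per bag. Hence the conditional expectation of each $\psi_a$, and of each demand term, can be computed by dynamic programming over the tree. ∎

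### 3.4 Proofs of the main theorems

Assume $\varepsilon\le\frac12$, and suppose the widths satisfy
$$C_0\sum_t1/w_t\le\varepsilon.\tag{3}$$
An optimum of zero is detected by a connectivity test, so assume the optimum is positive.

For a guess $\Phi>0$, let $P_\Phi$ be the set of nonnegative combinations $d$ of cut metrics with $\mathrm{dem}\cdot d=1$ and $\mathrm{cap}\cdot d\le\Phi$. This is a rational polyhedron defined by inequalities of polynomial encoding length. It is nonempty when $\Phi$ is at least the optimum.

Given a rational point $d$, the following procedure either separates $d$ from $P_\Phi$ or finds a good cut.

> **Procedure Separate-or-Round$(d)$**
> 1. If $d$ violates nonnegativity, a triangle inequality, $\mathrm{dem}\cdot d=1$ or $\mathrm{cap}\cdot d\le\Phi$, return that constraint.
> 2. Add $\varepsilon\Phi/\sum_e\mathrm{cap}(e)$ to all distances between distinct vertices. Apply Theorem 3.1 to the resulting metric.
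> 3. Apply Lemma 3.3 with $\lambda=(1+4\varepsilon)\Phi$. If it finds a cut, output the cut and stop. Otherwise return the inequality $(\mathrm{cap}'-\lambda\,\mathrm{dem})\cdot d'\ge0$ in the variable $d'$.

The inequality in Step 3 holds for all cut metrics, and hence on $P_\Phi$. The point $d$ violates it, because $\mathrm{cap}'\cdot d\le e^\varepsilon(1+\varepsilon)\Phi<\lambda$. Its encoding length is polynomial, independently of $d$.

The ellipsoid method finds a point of such a polyhedron, or proves it empty, with polynomially many calls to a separation oracle [GLS88, Chapter 6]. Run it with this procedure, and if it outputs a point, apply the procedure to that point as well. A point of $P_\Phi$ cannot be separated from $P_\Phi$. So if $P_\Phi\neq\emptyset$, the run stops with a cut $S$ satisfying
$$\mathrm{cap}(S)\le\mathrm{cap}'(S)<\rho(q)(1+4\varepsilon)\Phi\,\mathrm{dem}(S).$$
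Try as $\Phi$ all powers of $1+\varepsilon$ in the range allowed by the input numbers. This gives the factor $(1+O(\varepsilon))\rho(q)$ in time $2^{O(K)}\varepsilon^{-O(1)}\mathrm{poly}$. It remains to choose the parameters. Note that at most $L/\tau_j$ depths have rank $j$.

*Proof of Theorems 1.1 and 1.2.* Let $m=\lfloor L^{1/(2^q-1)}\rfloor+1$, and put
$$\tau_j=m^{2^{j-1}-1},\qquad w^{(j)}=\left\lceil\frac{C_0qL}{\varepsilon\tau_j}\right\rceil.$$
Then $\tau_{q+1}>L$ and (3) holds. Since $\tau_{j+1}/\tau_j=m\tau_j$, (1) gives $K\le4C_0^2q^2mL/\varepsilon$. Finally, rescale $\varepsilon$. ∎

*Proof of Theorem 1.3.* Take $\varepsilon=\frac12$. Let $\tau_j=2^{s_j}$, where $s_1=0$ and $s_{j+1}=1+\lfloor3s_j/2\rfloor$. Then $s_j+1\ge(3/2)^{j-1}$, so $\tau_{q+1}>L$ for some $q=O(\log\log(L+3))$. Also,
$$\tau_{j+1}/\tau_j\le2\tau_j^{1/2},\qquad\sum_j\tau_j^{-1/4}\le\sum_{i\ge0}2^{-i/4}<7.$$
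Put $w^{(j)}=\lceil14C_0L\tau_j^{-3/4}\rceil$. Then (3) holds, and (1) gives $K=O(C_0^2L)$. The factor is $O(\sqrt q)$. ∎

*Proof of Corollary 1.4.* Use $X=V$ and the parameters of Theorem 1.2, so that $W_a=U_a$ for all $a$. Let $d$ be the distance of a Sherali–Adams solution of level at least $K+2$. Apply Theorem 3.1 to $d$ plus an arbitrarily small positive constant. The local distributions form a feasible solution of our LP, with $\sum_a\mathbb E\psi_a=\mathrm{cap}'\cdot d$ and $z_e=d(e)$. By Lemma 3.2, some cut has sparsity at most $\rho(q)(\mathrm{cap}'\cdot d)/(\mathrm{dem}\cdot d)$. Now apply property 2 and rescale $\varepsilon$. ∎

## 4 Markov Chains with Few Steps

**Lemma 4.1.** *Let $\mu$ and $\nu$ be two distributions of a sequence $Y_0,\dots,Y_s$ of finite random variables, with $Y_0,Y_s\in\{0,1\}$. Suppose the sequence is a Markov chain under $\mu$, and every pair $(Y_{i-1},Y_i)$ has the same law under $\mu$ and $\nu$. Then*
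$$\Pr_\nu[Y_0\ne Y_s]\le\min\{s,\,3+3\sqrt s\}\cdot\Pr_\mu[Y_0\ne Y_s].$$

*Proof.* Let $p=\Pr_\mu[Y_0\ne Y_s]$. Put $A_0=Y_0$ and $A_i=\Pr_\mu[Y_s=1\mid Y_i]$ for $i\ge1$, so that $A_s=Y_s$. Let $\Delta_i=A_i-A_{i-1}$ and $g(t)=t(1-t)$.

For $i\ge2$, the Markov property gives $\mathbb E_\mu[\Delta_i\mid Y_0,\dots,Y_{i-1}]=0$. The increments are therefore orthogonal under $\mu$, and for $i\ge1$,
$$\sum_{j=1}^s\mathbb E\Delta_j^2=p,\qquad\mathbb E\,g(A_i)=\sum_{j>i}\mathbb E\Delta_j^2\le p.$$
Each expectation here depends on one consecutive pair only. So these relations also hold under $\nu$.

By Cauchy–Schwarz, $\mathbf 1[Y_0\ne Y_s]=(\sum_i\Delta_i)^2\le s\sum_i\Delta_i^2$. This gives the bound $sp$.

For the other bound, note that $g$ is 1-Lipschitz on $[0,1]$ and has integral $\frac16$. Hence
$$\tfrac16\,\mathbf 1[Y_0\ne Y_s]=\Big|\int_{A_0}^{A_s}g\Big|\le\sum_{i=1}^s\big(|\Delta_i|\,g(A_i)+\tfrac12\Delta_i^2\big).$$
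Take expectations under $\nu$. By Cauchy–Schwarz and $g^2\le g/4$, the right side has expectation at most $\sqrt p\sqrt{sp/4}+p/2$. ∎

**Remark 4.2.** The order $\sqrt s$ is best possible. The lower-bound construction of [CKR10], with $m$ states per layer and $\Theta(m^2)$ layers, loses a factor $\Omega(m)$.

*Proof of Lemma 3.2.* The sets $W_a^+\cup e$ also form a tree decomposition. Sampling from the top down with the distributions $\mu_{a,e}$ gives a distribution $\nu$. It agrees with $\mu$ on every $W_a^+$, and separates $e$ with probability $z_e$.

Choose nodes $a_x,a_y$ with $x\in W_{a_x}$ and $y\in W_{a_y}$, and let $a$ be their lowest common ancestor. Walk down from $a$ to $a_x$. Let $b_1$ be the first node after $a$ of rank at least 2. Let $b_{i+1}$ be the first node after $b_i$ of rank larger than that of $b_i$. This defines $r\le q-1$ nodes. We claim that any two consecutive sets in
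$$W_a^+,\ M_{b_1},\ \dots,\ M_{b_r},\ \{x\}\tag{4}$$
lie in a common enlarged bag.

If $b$ is a child of $c$ and has rank 1, then $M_b=M_c\cup B_b\supseteq W_c^+$ by property 4. So $W_a^+$ lies in the enlarged bag of the parent of $b_1$, which also contains $M_{b_1}$. If $r=0$, it lies in $W_{a_x}^+$.

Every ancestor remembered by $b_i$ has rank at least that of $b_i$. It is therefore still remembered by the parent of $b_{i+1}$, or by $a_x$ when $i=r$. This proves the claim.

Reverse (4), and continue from $W_a^+$ with the corresponding sequence for $y$. We obtain a sequence of sets from $\{x\}$ to $\{y\}$ with at most $2q$ steps. Let $Y_i$ be the labeling of the $i$-th set.

Under $\mu$, given the labels on $M_b$, the labels first sampled in the subtree of $b$ are independent of all other labels. Given the labels on $W_a^+$, the subtrees of different children of $a$ are independent. So, given $Y_i$, the earlier variables are independent of the later ones, and $(Y_i)$ is a Markov chain. By the claim, consecutive pairs have the same law under $\mu$ and $\nu$. Apply Lemma 4.1. ∎

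## 5 Separators with Few Portals

In this section, $Q$ is a connected $K_h$-minor-free graph with positive edge lengths $\ell$ and shortest-path distance $\mathrm{dist}$. The letter $C$ denotes a quantity bounded by $h^{O(1)}$, which may change from line to line.

**Theorem 5.1.** *Let $c\ge0$ be edge capacities, let $\mathrm{vol}=\sum_ec(e)\ell(e)$, let $\pi$ be a probability distribution on $V(Q)$, and let $\kappa$ be a positive integer. In expected polynomial time one can find a nonempty set $Z$ of at most $C\kappa$ vertices and a set $F$ of edges, such that every component of $Q-Z-F$ has $\pi$-weight at most $\frac18$, and*
$$\sum_{uv\in F}c(uv)\min_{z\in Z}\big(\mathrm{dist}(u,z)+\mathrm{dist}(z,v)\big)\le C\,\mathrm{vol}/\kappa.\tag{5}$$

We use three known facts about a $K_h$-minor-free graph on $N$ vertices.

- **(F1)** [Kos84, Tho84] It has at most $\sigma N$ edges, where $\sigma=O(h\sqrt{\log h})$.
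- **(F2)** [AST90] For any nonnegative vertex weights, one can find in polynomial time at most $h^{3/2}\sqrt N$ vertices whose removal leaves components of at most half the total weight.
- **(F3)** [KPR93, FT03] For any edge lengths and any $\Delta>0$, one can sample in polynomial time a partition into clusters of diameter at most $\Delta$, in which each edge $e$ is split with probability at most $\beta\ell(e)/\Delta$. Here $2\le\beta=O(h^2)$.

Diameters in (F3) are measured in the whole graph. Passing to components, we may assume that the clusters are connected.

### 5.1 Separators with two kinds of cost

**Lemma 5.2.** *Let $J$ be $K_h$-minor-free and $\emptyset\ne A\subseteq V(J)$.*

*(a) At most $\sigma|A|$ vertices outside $A$ have $h$ or more neighbors in $A$.*

*(b) If $A$ is a vertex cover and $\pi$ is a probability distribution on $V(J)$, one can find $C\sqrt{|A|}$ vertices whose removal leaves components of weight at most $\frac18$.*

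*Proof.* Scan the vertices $u\notin A$. If $u$ has two neighbors in $A$ that are not yet *linked*, link one such pair and call $u$ *special*. The links form a minor of $J$ on $A$, so at most $\sigma|A|$ vertices are special. Call the other vertices outside $A$ *ordinary*. The neighbors in $A$ of an ordinary vertex are pairwise linked, so there are fewer than $h$ of them. This proves (a).

For (b), let $J'$ be induced by $A$ and the special vertices. Give each vertex of $J'$ its own weight plus the weights of its ordinary neighbors. The new weights total at most $h$. Apply (F2) repeatedly to components of new weight greater than $\frac18$. There are $O(\log h)$ rounds, each with at most $8h$ applications. So the removed set $Y_0$ has size at most $C\sqrt{|A|}$.

Form $Y$ by adding to $Y_0$ the pair linked by each special vertex of $Y_0$, and all vertices with $\pi>\frac18$. Any two neighbors outside $Y$ of an ordinary vertex are linked by a special vertex outside $Y_0$. They therefore lie in one component of $J'-Y_0$.

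So a component of $J-Y$ is either a single ordinary vertex, or is contained in one component of $J'-Y_0$ together with its ordinary neighbors. In both cases its weight is at most $\frac18$. ∎

**Lemma 5.3.** *Let $J$ be $K_h$-minor-free, with vertex costs $b(v)\in[0,1]$ of total at most $N$. Suppose $V(J)$ is partitioned into at most $N$ connected sets, called cells. For any probability distribution $\pi$, one can find $Y\subseteq V(J)$ such that $b(Y)\le C\sqrt N$, the set $Y$ meets at most $C\sqrt N$ cells, and every component of $J-Y$ has weight at most $\frac18$.*

*Proof.* Starting from singletons, we merge vertices into connected groups in two stages.

In the first stage, repeatedly merge two adjacent groups in the same cell if each has cost at most 1. At the end, call a group a *root* if its cost exceeds 1 or it is a whole cell. There are at most $2N$ roots. Since cells are connected, every other group is adjacent to a root in its own cell.

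In the second stage, the roots stay unchanged. Call a non-root group *small* if it has cost at most 1 and meets fewer than $h$ cells. Merge adjacent small groups until no two are adjacent. Every group now has cost at most 2 and meets fewer than $2h$ cells.

Contract the groups to obtain a minor of $J$. At most $N$ groups have cost greater than 1. A non-root group meeting $h$ cells is adjacent to $h$ different roots, so by Lemma 5.2(a) there are at most $2\sigma N$ such groups. Thus the groups that are not small form a vertex cover of size at most $CN$. Apply Lemma 5.2(b), and let $Y$ be the union of the selected groups. ∎

### 5.2 Retractions with connected fibers

The procedure in the next lemma is from [EGK+14]. We include its analysis because we need bounds on the distance from a vertex to its image.

**Lemma 5.4.** *For every nonempty $T\subseteq V(Q)$, one can sample in polynomial time a map $\phi:V(Q)\to T$ and numbers $R(v)\ge\mathrm{dist}(v,\phi(v))$ as follows. The map fixes $T$, its fibers are connected, and*

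*(a) $\mathbb E R(v)\le C\,\mathrm{dist}(v,T)$ for every vertex $v$;*

*(b) $\mathbb E\big[\mathbf 1[\phi(u)\ne\phi(v)]\,(R(u)+R(v))\big]\le C\ell(uv)$ for every edge $uv$.*

*Proof.* Scale so that all lengths are at least 1. Initially only the vertices $t\in T$ are assigned, with $\phi(t)=t$ and $R(t)=0$.

In round $i=1,2,\dots$, sample an independent partition by (F3) with $\Delta=2^i$. Use a single cluster once $2^i$ exceeds the diameter. Consider each cluster containing an assigned vertex. Every component of its unassigned part has a previously assigned neighbor in the cluster. Give the whole component the image of one such neighbor, and set $R=2^{i+1}$ on it. By induction, the fibers stay connected and $\mathrm{dist}(v,\phi(v))\le R(v)$.

Suppose that after round $j$, the vertex $v$ is within distance $\delta$ of an assigned vertex. In each later round $i$ with $2^i\ge4\beta\delta$, a shortest path between them lies in one cluster with probability at least $\frac34$. Summing a geometric series gives
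$$\mathbb E[R(v)\mid\text{rounds }1,\dots,j]=O(2^j+\beta\delta).\tag{6}$$
The case $j=0$ proves (a). It also proves (b) when an end of the edge is in $T$.

Now let $u,v\notin T$, and put $\delta=\min\{\mathrm{dist}(u,T),\mathrm{dist}(v,T)\}$. Let $p_i$ be the probability that both are unassigned before round $i$. Let $\mathcal E_i$ be the event that, in addition, round $i$ splits $uv$ and assigns at least one of its ends. These events are disjoint, and $\phi(u)\ne\phi(v)$ implies that one of them occurs.

We have $\Pr[\mathcal E_i]\le p_i\beta\ell(uv)/2^i$, and $\mathcal E_i$ is impossible unless $2^{i+1}\ge\delta$. Once $2^i\ge4\beta\delta$, we have $p_{i+1}\le p_i/4$. Hence $\sum_{i:\,2^{i+1}\ge\delta}p_i=O(\log\beta)$. By (6), the expectation in (b) is at most
$$\sum_i\Pr[\mathcal E_i]\cdot O\big(2^i+\beta\ell(uv)\big)=O(\beta\log\beta)\,\ell(uv).\qquad∎$$

### 5.3 Proof of Theorem 5.1

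We may assume $\kappa\ge3$. If $c\equiv0$, then (5) is automatic and we may use any other capacities. So we may also assume $\mathrm{vol}=1$.

**Step 1: a net.** Give vertex $v$ the *mass* $\pi(v)+\sum_{e\ni v}c(e)\ell(e)$. The total mass is 3. Let $r(v)$ be the least radius for which the closed ball around $v$ has mass at least $\kappa^{-2}$.

Scan the vertices by increasing $r(v)$, and add $v$ to $T$ if its ball is disjoint from the balls already chosen. Then $|T|\le3\kappa^2$, and $\eta(v):=\mathrm{dist}(v,T)\le2r(v)$ for all $v$. In particular,
$$\text{for }v\notin T,\text{ the ball of radius }\eta(v)/4\text{ around }v\text{ has mass less than }\kappa^{-2}.\tag{7}$$

**Step 2: atoms.** Sample $\phi$ and $R$ by Lemma 5.4. Independently, sample a partition $\mathcal P$ as follows. The vertices of $T$ are singletons. Choose $\xi\in[0,1)$ uniformly, and give $v\notin T$ the level $\lfloor\log_2\eta(v)+\xi\rfloor$. Divide the vertices of level $j$ according to a partition of $Q$ from (F3) with $\Delta=2^{j-4}$.

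The part containing $v\notin T$ has diameter at most $\eta(v)/8$. An edge $uv$ with $\eta(u)\ge\eta(v)$ and $\eta(u)>0$ is split with probability $O(\beta\ell(uv)/\eta(u))$. This is trivial if $\ell(uv)>\eta(u)/2$. Otherwise, the two levels differ with probability at most $3\ell(uv)/\eta(u)$, and (F3) bounds the remaining probability.

The *atoms* are the connected components of the intersections of parts of $\mathcal P$ with fibers of $\phi$. Give an edge $uv$ joining different atoms the *price*
$$c(uv)\big(\ell(uv)+R(u)+R(v)\big),$$
and give all other edges price zero.

The expected price of $uv$ is at most $Cc(uv)\ell(uv)$. When $\phi$ splits the edge, this follows from Lemma 5.4(b). When $\mathcal P$ splits it, this follows from independence, Lemma 5.4(a), and the probability bound above. Resample until the total price is at most twice this bound on its expectation. The total is then at most $C$.

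**Step 3: choosing atoms.** Contract the atoms to obtain a minor $J$. For an atom $A$, let $p(A)$ be the total price of the edges leaving it, and put
$$b(A)=\min\{1,\kappa^2p(A)\}.$$
These costs total at most $C\kappa^2$. The fibers of $\phi$ divide $J$ into at most $3\kappa^2$ connected cells. Lemma 5.3 gives a set $Y$ of atoms with $b(Y)\le C\kappa$ that meets at most $C\kappa$ fibers. Every component of $J-Y$ has weight at most $\frac18$.

**Step 4: portals and cut edges.** Put $\phi(A)$ into $Z$ for every $A\in Y$. Then treat each $A\in Y$ that is not a singleton of $T$ as follows.

*If $b(A)<1$*, put all edges leaving $A$ into $F$. Using the portal $\phi(A)$, they contribute at most $2p(A)=2b(A)/\kappa^2$ to (5).

*If $b(A)=1$*, choose $z\in A$ and add it to $Z$. For $s\in[\eta(z)/8,\eta(z)/4]$, the ball of radius $s$ around $z$ contains $A$. If $s$ is uniform, an edge $e$ leaves this ball with probability at most $\min\{1,8\ell(e)/\eta(z)\}$. When it does, it contributes at most $c(e)(\eta(z)/2+\ell(e))$ to (5). Its expected contribution is therefore at most $5c(e)\ell(e)$.

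Only edges with an end within distance $\eta(z)/4$ of $z$ can leave the ball. By (7), some $s$ gives a total contribution of at most $5/\kappa^2=5b(A)/\kappa^2$. Put the edges leaving that ball into $F$.

Altogether $|Z|\le C\kappa$, and the sum in (5) is at most $5b(Y)/\kappa^2\le C/\kappa$. The set $Z$ is nonempty because $Y$ is.

Finally, consider a component of $Q-Z-F$. If it meets no atom of $Y$, it lies within a component of $J-Y$. Otherwise it meets some $A\in Y$. This atom is not a singleton of $T$, since such a vertex would be in $Z$. So the component lies inside $A$, or inside the ball chosen for $A$. By (7), its weight is less than $\kappa^{-2}<\frac18$. ∎

## 6 Building the Decomposition

We now prove Theorem 3.1. For $0\le t<L$, put
$$\kappa_t=\min_{t<s\le L}2^{s-1-t}w_s.$$
Then $\kappa_t\le w_{t+1}$ and
$$\sum_t\frac1{\kappa_t}\le\sum_s\sum_{t<s}\frac{2^{-(s-1-t)}}{w_s}\le2\sum_s\frac1{w_s}.\tag{8}$$

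**Construction.** Each node holds a *piece* $(Q,c,B)$. Here $Q$ is a connected $K_h$-minor-free graph on a subset of $V$, the function $c$ gives its capacities, and $B\subseteq V(Q)$. Every edge $uv$ has length $d(u,v)$, so $d\le\mathrm{dist}_Q$. The root holds $(G,\mathrm{cap},\emptyset)$, and initially $\mathrm{cap}'=0$.

Consider a node of depth $t$, and let $I=(X\cap V(Q))\setminus B$. If $I=\emptyset$, the node is final. Its bag is $V(Q)$, and we add $c$ to $\mathrm{cap}'$.

Otherwise the node is inner. Let $\pi$ be the average of the uniform distributions on $I$ and on $B$, or the uniform distribution on $I$ if $B=\emptyset$. Apply Theorem 5.1 with $\kappa=\kappa_t$ to obtain $Z$ and $F$. The bag of the node is $B\cup Z$.

Create one child for each component $A$ of $Q-Z-F$. To define it, sample a map $\phi_A$ by Lemma 5.4, applied to $Q$ with $T=A\cup Z$. Contracting the fibers gives a connected minor $Q_A$ on $A\cup Z$ that contains $Q[A\cup Z]$. The child holds $(Q_A,c_A,(B\cap A)\cup Z)$. The capacities $c_A$ are obtained by passing on the capacity of each edge $uv$ of $Q$ as follows.

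- If $u,v\in Z$, add it to $\mathrm{cap}'$.
- Otherwise, if $u,v\in A\cup Z$ for a component $A$, add it to the same edge of $Q_A$.
- Otherwise, $u\in A$ and $v\in A'$ for different components, so $uv\in F$. Let $z$ attain the minimum for $uv$ in (5). The image under $\phi_A$ of a shortest $u$–$z$ path is a $u$–$z$ walk in $Q_A$. Add $c(uv)$ along this walk. Do the same for $v$ and $z$ in $Q_{A'}$.

By Lemma 5.4(b) and the triangle inequality, every edge $xy$ of $Q$ satisfies $\mathbb E\,d(\phi_A(x),\phi_A(y))\le C\,d(x,y)$. Together with (5), this bounds the expected volume of all the new walks by $C(c\cdot d)/\kappa_t$. Resample the maps until their volume is at most twice this bound.

**Depth and validity.** Every component satisfies $|A\cap I|\le|I|/4$ and $|A\cap B|\le|B|/4$. The set $I$ of the child is $A\cap I$. Since $4^L>|X|$, all nodes of depth $L$ are final.

The sets $I$ at any one depth are disjoint, and each node has at most $n$ children. So the tree has polynomial size.

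A vertex of $Q$ outside the node's bag passes to exactly one child. A vertex in the bag passes to a child only as a member of that child's set $B$, and is then in the child's bag. By induction, the bags form a tree decomposition whose boundaries are the sets $B$. Every pair added to $\mathrm{cap}'$ lies in a bag. Properties 4 and 5 follow from the construction.

**Boundary sizes.** A child of a depth-$t$ node has boundary size at most $|B|/4+C\kappa_t$. So a boundary at depth $s$ has size at most
$$\sum_{t<s}4^{-(s-1-t)}C\kappa_t\le C\sum_{t<s}2^{-(s-1-t)}w_s\le2Cw_s.$$
This is property 3.

**Capacities.** Each step either keeps the capacity of an edge, or moves it onto a walk of at most $2n$ edges with the same ends. No cut decreases, which gives property 1 and the bound on multiplicities.

The steps at depth $t$ multiply the total volume by at most $1+C/\kappa_t$. Property 2 now follows from (8). ∎

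## References

[AF09] R. Andersen, U. Feige. Interchanging distance and capacity in probabilistic mappings. arXiv:0907.3631.

[AST90] N. Alon, P. Seymour, R. Thomas. A separator theorem for graphs with an excluded minor and its applications. STOC 1990.

[CGKL21] V. Cohen-Addad, A. Gupta, P. N. Klein, J. Li. A quasipolynomial $(2+\varepsilon)$-approximation for planar sparsest cut. STOC 2021. arXiv:2105.15187.

[CKM+21] P. Chalermsook, M. Kaul, M. Mnich, J. Spoerhase, S. Uniyal, D. Vaz. Approximating sparsest cut in low-treewidth graphs via combinatorial diameter. arXiv:2111.06299.

[CKR10] E. Chlamtac, R. Krauthgamer, P. Raghavendra. Approximating sparsest cut in graphs of bounded treewidth. APPROX 2010. arXiv:1006.3970.

[CLPP23] V. Cohen-Addad, H. Le, M. Pilipczuk, M. Pilipczuk. Planar and minor-free metrics embed into metrics of polylogarithmic treewidth with expected multiplicative distortion arbitrarily close to 1. FOCS 2023. arXiv:2304.07268.

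[CMV21] V. Cohen-Addad, T. Mömke, V. Verdugo. A 2-approximation for the bounded treewidth sparsest cut problem in FPT time. arXiv:2111.06163.

[EGK+14] M. Englert, A. Gupta, R. Krauthgamer, H. Räcke, I. Talgam-Cohen, K. Talwar. Vertex sparsifiers: new results from old techniques. SIAM J. Comput., 2014.

[FT03] J. Fakcharoenphol, K. Talwar. An improved decomposition theorem for graphs excluding a fixed minor. APPROX 2003.

[GLS88] M. Grötschel, L. Lovász, A. Schrijver. *Geometric Algorithms and Combinatorial Optimization.* Springer, 1988.

[GNRS04] A. Gupta, I. Newman, Y. Rabinovich, A. Sinclair. Cuts, trees and $\ell_1$-embeddings of graphs. Combinatorica, 2004.

[GTW13] A. Gupta, K. Talwar, D. Witmer. Sparsest cut on bounded treewidth graphs: algorithms and hardness results. STOC 2013. arXiv:1305.1347.

[Kos84] A. Kostochka. Lower bound of the Hadwiger number of graphs by their average degree. Combinatorica, 1984.

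[KPR93] P. Klein, S. Plotkin, S. Rao. Excluded minors, network decomposition, and multicommodity flow. STOC 1993.

[Le26] H. Le. Planar graphs embed into graphs with treewidth $O(\log n/\epsilon)$. arXiv:2611.31072.

[Ope26a] OpenAI. Planar graph metrics embed into $L_1$ with constant distortion. Preprint, github.com/openai/math, 2026.

[Ope26b] OpenAI. $L_1$ embeddings of graphs of bounded treewidth. Preprint, github.com/openai/math, 2026.

[Räc08] H. Räcke. Optimal hierarchical decompositions for congestion minimization in networks. STOC 2008.

[Rao99] S. Rao. Small distortion and volume preserving embeddings for planar and Euclidean metrics. SoCG 1999.

[Tho84] A. Thomason. An extremal function for contractions of graphs. Math. Proc. Cambridge Philos. Soc., 1984.
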